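\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathcal L}
\newcommand{\BL}{\mathbb L}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[Ground states for the twisted Laplacian]{Ground states of the nonlinear Schr\"odinger equation for the twisted Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35Q55, Secondary 35A02, 35B06, 35J61, 26D10}
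\keywords{Twisted Laplacian, constant magnetic field, ground states, rearrangement, uniqueness, orbital stability}

\begin{abstract}
We determine all ground states of the focusing nonlinear Schr\"odinger equation for the twisted Laplacian on $\C^n$ and on $\C^n\times\R$. This covers every nonzero constant magnetic field in dimensions two and three. For every field strength and every energy subcritical power, the ground state is unique up to a phase and a magnetic translation, and it is positive, symmetric and nondegenerate. For mass subcritical powers it is orbitally stable at every frequency. The proofs rest on a rearrangement which decreases the magnetic energy, and on correlation inequalities which take the place of Sturm's theory for nonradial solutions.
\end{abstract}

\maketitle

\section{Introduction}

A charged quantum particle in a magnetic field with vector potential $A$ is described by the equation
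$$i\partial_tu+\nabla_A^2u=0,\qquad \nabla_A=\nabla-iA.$$
On $\C^n$, with $z=x+iy$ and $A=\frac12(y,-x)$, the field is constant and $-\nabla_A^2$ is the twisted Laplacian, or special Hermite operator,
$$\LL=-\Delta+\frac14|z|^2-i\sum_{j=1}^n\Big(x_j\frac{\partial}{\partial y_j}-y_j\frac{\partial}{\partial x_j}\Big).$$
The bottom of its spectrum is $n$. In three dimensions a constant field leaves one direction free. To include this case we work on
$$\R^d=\C^n\times\R^k,\qquad d=2n+k,\quad k\in\{0,1\},$$
with points $X=(z,w)$ and the operator $\BL=\LL-\partial_w^2$. When $k=0$ the variable $w$ is absent and $\BL=\LL$. After a rotation, a dilation and a change of gauge, every nonzero constant field in $\R^2$ or $\R^3$ is of this form.

We consider the initial value problem
\begin{equation}\label{nls}
i\partial_tu-\BL u=-|u|^{p-1}u,\qquad u(0)=f,
\end{equation}
where $p>1$ and $(d-2)p<d+2$ throughout. Ratnakumar and Sohani \cite{RS} proved local well posedness for the twisted Laplacian in this range of powers, in a Sobolev space $\tilde W^{1,2}(\C^n)$ built on the operators
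$$L_j=\partial_{x_j}+\tfrac i2y_j,\qquad M_j=\partial_{y_j}-\tfrac i2x_j .$$
The problem is also locally well posed in the energy space $H^1_A=\{u\in L^2:\nabla_Au\in L^2\}$, with conservation of mass and energy and the usual blowup alternative, see \cite{CE}, \cite{C}, \cite{Mi}. The operators $L_j$, $M_j$ and $\partial_w$ generate the magnetic translations
$$T_au(z,w)=e^{\frac i2\im(z\cdot\overline{a'})}\,u(z+a',w+a''),\qquad a=(a',a'')\in\C^n\times\R^k,$$
which commute with $\nabla_A$.

The basic nonlinear objects for \eqref{nls} are the standing waves $e^{i\omega t}u(X)$, where
\begin{equation}\label{stat}
\BL u+\omega u=|u|^{p-1}u,\qquad \omega>-n .
\end{equation}
As the field has been normalised, the parameter $\omega$ measures its strength. Weak fields correspond to $\omega\to\infty$ and strong fields to $\omega$ near $-n$. A \emph{ground state} is a solution of \eqref{stat} which attains
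\begin{equation}\label{sigma}
\sigma(\omega)=\inf_{0\ne u\in H^1_A}\frac{\|\nabla_Au\|_2^2+\omega\|u\|_2^2}{\|u\|_{p+1}^2}.
\end{equation}
Equivalently, it is a nonzero solution of least action. For $k=0$ complex conjugation maps $H^1_A$ onto $\tilde W^{1,2}$. Thus \eqref{sigma} is also the sharp form of the Sobolev embedding on which \cite{RS} is based.

Without a magnetic field the ground state is positive, radial, unique and nondegenerate \cite{GNN}, \cite{Kw}, \cite{W}, and much of the theory of the focusing equation starts from these facts. With a field, the existence of ground states goes back to Esteban and Lions \cite{EL}, and Cazenave and Esteban \cite{CE} proved the stability of sets of minimisers. See \cite{ALZ}, \cite{AGLM} for recent work in these directions. Symmetry and uniqueness were left open. Bonheure, Nys and Van Schaftingen \cite{BNV} established them for sufficiently weak fields, by perturbation from the nonmagnetic case. In the plane, Dolbeault, Esteban, Laptev and Loss \cite{DELL} gave bounds for $\sigma(\omega)$ and numerical evidence for symmetry. To our knowledge the problem for general field strength has remained open in every dimension.

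There are two difficulties. First, ground states are a priori complex valued and may have vortices, so reflection methods do not apply. Schwarz rearrangement can increase the magnetic energy, as it does for $\bar z_1e^{-|z|^2/4}$. Second, for $k=1$ even a symmetric solution depends on two variables, so the ODE methods for uniqueness are not available.

Our first theorem removes the first difficulty. We write $E^*$ for the centred ball with the same measure as $E$, and $v^*$ for the Schwarz rearrangement of $v\ge0$.

\begin{Theorem}[Magnetic rearrangement]\label{thm1}
To each $u\in L^2(\C^n)$ one can associate a radial function $u^\sharp\ge0$, with $e^{|z|^2/4}u^\sharp$ nonincreasing in $|z|$, such that the following hold.
\begin{enumerate}
\item[(a)] $\|u^\sharp\|_2=\|u\|_2$ and $\|u^\sharp-v^\sharp\|_2\le\|u-v\|_2$.
\item[(b)] $\int_E|u|^2\le\int_{E^*}(u^\sharp)^2$ for every measurable set $E$.
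\item[(c)] If $u\in H^1_A$, then $u^\sharp\in H^1_A$ and $\|\nabla_Au^\sharp\|_2\le\|\nabla_Au\|_2$.
\end{enumerate}
\end{Theorem}

The main result of the paper is the following classification.

\begin{Theorem}[Symmetry, uniqueness and nondegeneracy]\label{thm2}
For every $\omega>-n$ there is a positive function $Q_\omega$ of $(|z|,|w|)$, strictly decreasing in each variable, such that the ground states of \eqref{stat} are exactly the functions
$$e^{i\theta}\,T_aQ_\omega,\qquad\theta\in\R,\ a\in\R^d.$$
The map $\omega\mapsto Q_\omega\in H^1_A$ is of class $C^1$. The solutions $\xi\in H^1_A$ of the linearised equation
\begin{equation}\label{lin}
\BL\xi+\omega\xi=Q_\omega^{p-1}\xi+(p-1)Q_\omega^{p-1}\re\xi
\end{equation}
are exactly the real linear combinations of $iQ_\omega$, $L_jQ_\omega$, $M_jQ_\omega$ and, if $k=1$, $\partial_wQ_\omega$.
\end{Theorem}

We can now discuss the stability of a single standing wave, rather than that of a set of minimisers.

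\begin{Definition}
We call $Q_\omega$ \emph{stable} if for each $\epsilon>0$ there is $\delta>0$ with the following property. Whenever $\|f-Q_\omega\|_{H^1_A}<\delta$, the solution of \eqref{nls} is global and $\inf_{\theta,a}\|u(t)-e^{i\theta}T_aQ_\omega\|_{H^1_A}<\epsilon$ for all $t\in\R$.
\end{Definition}

\begin{Theorem}[Stability]\label{thm3}
Let $N(\omega)=\|Q_\omega\|_2^2$. If $N'(\omega)>0$, then $Q_\omega$ is stable. If $p<1+4/d$, or if $k=0$ and $p=1+4/d$, then $N'(\omega)>0$ for all $\omega>-n$.
\end{Theorem}

\begin{Remark}
Theorem \ref{thm1} contains the magnetic Faber--Krahn inequality on $\C^n$. Indeed, if $u$ vanishes outside an open set $\Omega$ of finite measure, then $u^\sharp$ vanishes outside $\Omega^*$ by (a) and (b). So the bottom of the Dirichlet spectrum of $\LL$ on $\Omega$ is at least that on $\Omega^*$. For $n=1$ this is a theorem of Erd\H os \cite{E}. If instead $\LL u=nu$, then $u^\sharp$ is a Gaussian by (c), and (b) becomes the concentration inequality of Nicola and Tilli \cite{NT}.
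\end{Remark}

\begin{Remark}
For $k=1$, Theorem \ref{thm2} also gives uniqueness and nondegeneracy of the ground state for the partially confining potential $\frac14|z|^2$, a model studied in \cite{BBJV}. We know of earlier results of this kind only in perturbative regimes. We do not treat constant fields with several distinct nonzero strengths, which occur for $d\ge4$.
\end{Remark}

The proofs use several earlier ideas. For $n=1$ the inequality in Proposition \ref{erdos} is essentially that of Erd\H os \cite{E}. We derive it in all dimensions from an identity whose constant coefficient case underlies the estimates of Loss and Thaller \cite{LT} and of \cite{DELL}. The function $u^\sharp$ is built from Halperin's level function \cite{Ha}. Correlation inequalities were applied to linear magnetic Schr\"odinger operators by Avron, Herbst and Simon \cite{AHS}. Here they replace the oscillation argument of \cite{CGNT}, \cite{FL}. We pass from nondegeneracy to uniqueness by continuation, as Frank and Lenzmann do in \cite{FL}. For $k=0$, uniqueness among positive radial solutions is known by ODE methods \cite{HO}, \cite{SW}, but we shall not need this.

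The plan of the paper is as follows. Section \ref{s2} collects some identities for the twisted Laplacian. Theorem \ref{thm1} is proved in Section \ref{s3}, and the symmetry of ground states in Section \ref{s4}. Section \ref{s5} contains the monotonicity estimates. Theorems \ref{thm2} and \ref{thm3} are proved in Sections \ref{s6} and \ref{s7}. Three standard lemmas are recalled in the Appendix.

\section{Some identities for the twisted Laplacian}\label{s2}

Put $\partial_j=\partial_{x_j}-i\partial_{y_j}$ and $Z_j=\partial_j+\frac12\bar z_j$. Then $\LL=n+\sum_jZ_j^*Z_j$, so on $\C^n$
\begin{equation}\label{pauli}
\|\nabla_Au\|_2^2=n\|u\|_2^2+\sum_{j=1}^n\|Z_ju\|_2^2 .
\end{equation}
By cutting off at large $|z|$ we see that any $u\in L^2\cap H^1_{loc}$ with $Z_ju\in L^2$ for all $j$ belongs to $H^1_A$. We recall that $C_c^\infty$ is dense in $H^1_A$. We also recall that $\nabla|u|=\re(\bar u\,\nabla_Au)/|u|$ where $u\neq0$, so that $|u|\in H^1$, see \cite[Chapter 7]{LL}.

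On $\R^d$ let
$$H=-\Delta+\tfrac14|z|^2,\qquad\Sigma=\{u\in H^1:|z|u\in L^2\}.$$
For real $u$ we have $\|\nabla_Au\|_2^2=\langle Hu,u\rangle$. On functions whose angular part in $z$ is a spherical harmonic of bidegree $(j,l)$, we have $\BL=H+j-l$. In particular, for positive functions radial in $z$, equation \eqref{stat} reads
\begin{equation}\label{real}
(H+\omega)Q=Q^p .
\end{equation}

We use the variables $r=|z|$ and $s=r^2/2$. If $Y(z)$ is a homogeneous harmonic polynomial of degree $\ell$, then $(H+\omega)\big(Yf(s,w)\big)=Y\A_\ell f$, where
$$\A_\ell=-2s\partial_s^2-2(n+\ell)\partial_s+\frac s2+\omega-\partial_w^2 .$$
A direct computation gives
\begin{equation}\label{comm}
(\partial_s\pm\tfrac12)\,\A_\ell=(\A_{\ell+1}\pm1)\,(\partial_s\pm\tfrac12).
\end{equation}

\begin{Lemma}\label{alg}
Let $Q$ be a smooth positive solution of \eqref{real}, radial in $z$. Put
$$P=Q^{p-1},\qquad\alpha=-Q_s+\tfrac12Q,\qquad\beta=-Q_s-\tfrac12Q,\qquad\chi=Q_{ss}-\tfrac14Q .$$
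Then for $\ell\ge1$
\begin{align}
(\A_\ell-\ell)\alpha&=\tfrac{p+1}2P\alpha+\tfrac{p-1}2P\beta+2(\ell-1)\chi,\label{ea}\\
(\A_\ell+\ell)\beta&=\tfrac{p-1}2P\alpha+\tfrac{p+1}2P\beta+2(\ell-1)\chi,\label{eb}\\
(\A_2-pP)\chi&=p(p-1)Q^{p-2}Q_s^2+\tfrac{p-1}4Q^p .\label{ec}
\end{align}
If $\beta\ge0$ everywhere, then $\beta>0$ for $s>0$. The same holds for $\chi$.
\end{Lemma}

\begin{proof}
Apply $\partial_s\mp\frac12$ to $\A_0Q=Q^p$, and use \eqref{comm} with $-Q_s=\frac12(\alpha+\beta)$ and $Q=\alpha-\beta$. This gives \eqref{ea} and \eqref{eb} for $\ell=1$. The general case follows from $\A_\ell=\A_1-2(\ell-1)\partial_s$ and
$$-2\alpha_s-\alpha=-2\beta_s+\beta=2\chi .$$
Applying both operators in succession gives \eqref{ec}.

Suppose $\beta\ge0$ vanishes at a point with $s>0$. This is an interior minimum, so $(\A_1+1)\beta\le0$ there. But the right side of \eqref{eb} with $\ell=1$ is positive there, since $\alpha=\beta+Q$. For $\chi$ we argue in the same way with \eqref{ec}.
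\end{proof}

\section{A rearrangement for the twisted Laplacian}\label{s3}

In this section all functions are defined on $\C^n$, and a prime on a radial function denotes $d/dr$. We begin with an identity which refines the diamagnetic inequality.

\begin{Lemma}\label{calib}
Let $u\in H^1_A$, $\rho=|u|$, and let $g:(0,\infty)\to[0,1]$ be a Borel function. Put
$$\Gamma(t)=\int_0^t\tau g(\tau)\,d\tau,\qquad G(t)=\int_0^t\sqrt{2g(\tau)-g(\tau)^2}\,d\tau .$$
Then
\begin{equation}\label{id}
\sum_j\|Z_ju\|_2^2=\|\nabla G(\rho)\|_2^2-2n\int\Gamma(\rho)+\sum_j\Big\|Z_ju-g(\rho)\frac u\rho\,\partial_j\rho\Big\|_2^2,
\end{equation}
where terms containing $g(\rho)$ are zero on the set $\{\rho=0\}$.
\end{Lemma}

\begin{proof}
After expanding the last square, we have to show that
\begin{equation}\label{id2}
\re\sum_j\int Z_ju\;g(\rho)\frac{\bar u}\rho\,\overline{\partial_j\rho}=\int g(\rho)|\nabla\rho|^2-n\int\Gamma(\rho).
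\end{equation}
Let first $u\in C_c^\infty(\C^n)$ and $g\in C_c^\infty(0,\infty)$. Then $\varphi=\Gamma(\rho)$ is smooth and compactly supported in $\{u\ne0\}$, and the left side of \eqref{id2} equals $\re\sum_j\int(Z_ju/u)\,\overline{\partial_j\varphi}$. Writing locally $u=\rho e^{i\theta}$, we have
$$\frac{Z_ju}u=\frac{\partial_j\rho}\rho+i\partial_j\theta+\frac{\bar z_j}2 .$$
The first term contributes $\int g(\rho)|\nabla\rho|^2$. The second contributes $\sum_j\int(\theta_{y_j}\varphi_{x_j}-\theta_{x_j}\varphi_{y_j})$, which vanishes because $d\theta$ is a closed form on $\{u\ne0\}$. The third contributes $\frac12\int(x\cdot\nabla_x+y\cdot\nabla_y)\varphi=-n\int\varphi$.

For such $g$, both sides of \eqref{id2} are continuous in $u\in H^1_A$, so the identity holds for all $u$. For fixed $u$, both sides are integrals of $g$ against finite signed measures on $(0,\infty)$. These measures agree on test functions, and hence coincide.
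\end{proof}

\begin{Proposition}\label{erdos}
Let $u\in H^1_A$ and $v=|u|^*$. Then
\begin{equation}\label{pos}
\sum_j\|Z_ju\|_2^2\ge\int\Big(|v'|-\frac r2v\Big)_+^2dz .
\end{equation}
Suppose that equality holds, that $v$ is positive and $C^1$, and that $v'+\frac r2v<0$ for $r>0$. Then $u=e^{i\theta}T_av$ for some $\theta\in\R$ and $a\in\C^n$.
\end{Proposition}

\begin{proof}
The profile $v$ is locally absolutely continuous on $(0,\infty)$, and it is injective on the set where $v'$ exists and is negative. So there is a Borel function $g$ with values in $[0,1]$ such that
$$g(v)\,|v'|=\Big(|v'|-\frac r2v\Big)_+\quad\text{a.e.}$$
We use this $g$ in \eqref{id}. Since $G$ is nondecreasing, $G(\rho)^*=G(v)$, and the P\'olya--Szeg\H o inequality gives $\|\nabla G(\rho)\|_2\ge\|\nabla G(v)\|_2$. By equimeasurability and Tonelli's theorem,
$$2n\int\Gamma(\rho)=2n\int\Gamma(v)=\int r\,v\,g(v)\,|v'|\,dz .$$
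Hence the right side of \eqref{id} is at least
$$\int\Big[2g(v)|v'|\Big(|v'|-\frac r2v\Big)-g(v)^2|v'|^2\Big]dz,$$
which is the right side of \eqref{pos}.

In the case of equality, $\|\nabla G(\rho)\|_2=\|\nabla G(v)\|_2$ and the last term in \eqref{id} vanishes. Under the stated hypotheses $G$ is strictly increasing on the range of $v$, and $\nabla G(v)\ne0$ a.e. By the theorem of Brothers and Ziemer \cite{BZ}, equality in the P\'olya--Szeg\H o inequality then forces $G(\rho)$ to be a translate of $G(v)$. After a magnetic translation we have $u=ev$ with $|e|=1$. Since $Z_jv=g(v)\partial_jv$, the vanishing of the last term in \eqref{id} says that $\partial_je=0$ for all $j$. So $e$ is antiholomorphic with modulus one, and is therefore constant.
\end{proof}

The positive part in \eqref{pos} ignores the region where $v$ decays more slowly than the Gaussian. We now modify $v$ in that region.

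Let $f\ge0$ be integrable on a bounded interval $(0,T)$. Its \emph{level function} $f^\circ$ is the derivative of the least concave majorant of $\tau\mapsto\int_0^\tau f$. It is nonnegative and nonincreasing, and
\begin{equation}\label{level}
\int_0^\tau f^\circ\ge\int_0^\tau f,\quad\text{with equality for }\tau=T .
\end{equation}
For a.e.\ $\tau$ we have $f^\circ(\tau)=\inf_{a<\tau}\sup_{b>\tau}(b-a)^{-1}\int_a^bf$. Thus the map $f\mapsto f^\circ$ is order preserving and positively homogeneous.

\begin{Definition}
Let $d\gamma=e^{-|z|^2/2}dz$. Regard radial functions as functions of $\tau=\gamma(\{|z|<r\})\in(0,(2\pi)^n)$. For $u\in L^2(\C^n)$ we put
$$F=e^{r^2/4}|u|^*,\qquad\tilde F=\sqrt{(F^2)^\circ},\qquad u^\sharp=e^{-r^2/4}\tilde F .$$
\end{Definition}

\begin{proof}[Proof (of Theorem \ref{thm1})]
The equality of norms and (b) follow from \eqref{level} and the inequality $\int_E|u|^2\le\int_{E^*}(|u|^*)^2$.

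For $f,h\ge0$ and $c>0$ we have $\min(f^\circ,ch^\circ)\ge\min(f,ch)^\circ$. Hence $\int\min(f^\circ,ch^\circ)\ge\int\min(f,ch)$. In view of the formula
$$\sqrt{fh}=\frac14\int_0^\infty\min(f,ch)\,c^{-3/2}\,dc,$$
this gives $\int\sqrt{f^\circ h^\circ}\ge\int\sqrt{fh}$. Therefore $\langle u^\sharp,v^\sharp\rangle\ge\langle|u|^*,|v|^*\rangle\ge|\langle u,v\rangle|$, which proves (a).

Now let $u\in H^1_A$. Then $F$ is locally absolutely continuous for $r>0$, so the primitive of $F^2$ is $C^1$ in $\tau$. Its concave majorant has the same derivative at interior contact points, and is affine on each component of the complement of the contact set. Thus $\tilde F$ is continuous, equals $F$ on the contact set, and is constant on each such component. If $r_1<r_2$ and $\tilde F(r_1)>\tilde F(r_2)$, let $a$ and $b$ be the first and last contact points in $[r_1,r_2]$. Then
$$\tilde F(r_1)-\tilde F(r_2)=F(a)-F(b)\le\int_{r_1}^{r_2}(F')_-\,dr .$$
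It follows that $\tilde F$ is locally absolutely continuous and $|\tilde F'|\le(F')_-$ a.e. A point is removable for $H^1$ in dimension $2n\ge2$, so $u^\sharp\in H^1_{loc}$. Since $Z_ju^\sharp=e^{-r^2/4}\partial_j\tilde F$, we get with $v=|u|^*$
\begin{equation}\label{chain}
\sum_j\|Z_ju^\sharp\|_2^2=\int|\tilde F'|^2d\gamma\le\int\Big(|v'|-\frac r2v\Big)_+^2dz\le\sum_j\|Z_ju\|_2^2 .
\end{equation}
Now (c) follows from \eqref{pauli}.
\end{proof}

\begin{Lemma}\label{convex}
Let $q>2$ and suppose that $u,u^\sharp\in L^2\cap L^q$. Then $\|u\|_q\le\|u^\sharp\|_q$, with equality only if $u^\sharp=|u|^*$.
\end{Lemma}

\begin{proof}
Let $v=|u|^*$. By convexity, $(u^\sharp)^q-v^q\ge\frac q2v^{q-2}\big((u^\sharp)^2-v^2\big)$, with strict inequality where $u^\sharp\ne v$. The function $v^{q-2}$ is a superposition of indicator functions of centred balls. So the right side has a nonnegative integral, by \eqref{level}.
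\end{proof}

\section{Symmetry of ground states}\label{s4}

We call a function on $\R^d$ \emph{symmetric} if it depends only on $r=|z|$ and $\eta=|w|$. Let $\K$ be the cone of symmetric functions $u\ge0$ such that $e^{r^2/4}u$ is nonincreasing in $r$ and in $\eta$. If $Q\in\Sigma$ is a positive solution of \eqref{real}, we write
$$P=Q^{p-1},\qquad\Lambda_-=H+\omega-P,\qquad\Lambda_+=H+\omega-pP .$$
The regularity and decay of $Q$ are recalled in Lemma \ref{decay}. The essential spectra of $\Lambda_\pm$ lie in $[n+\omega,\infty)$. Moreover $\Lambda_-\ge0$, with kernel spanned by $Q$.

\begin{Definition}
We denote by $\B_\omega$ the set of nonzero solutions $Q\in\K\cap\Sigma$ of \eqref{real} for which $\Lambda_+$ has exactly one negative eigenvalue on symmetric functions, counted with multiplicity.
\end{Definition}

\begin{Proposition}\label{sym}
Ground states exist, and each of them has the form $e^{i\theta}T_aQ$ with $Q\in\B_\omega$.
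\end{Proposition}

\begin{proof}
Existence follows from Lemma \ref{compact}. Let $u$ be a ground state and put $Q(\cdot,w)=u(\cdot,w)^\sharp$. By Theorem \ref{thm1}(a), applied to difference quotients in $w$,
$$\|Q\|_2=\|u\|_2,\qquad\|\partial_wQ\|_2\le\|\partial_wu\|_2 .$$
By \eqref{chain}, the magnetic energy in $z$ does not increase on almost any slice. By Lemma \ref{convex}, $\|Q\|_{p+1}\ge\|u\|_{p+1}$. As $u$ is a minimiser, all these inequalities are equalities. So $Q$ is a ground state, and for a.e.\ $w$ we have $Q(\cdot,w)=|u(\cdot,w)|^*$ with equality throughout \eqref{chain}.

Being nonnegative and radial in $z$, the function $Q$ solves \eqref{real}, and so it is smooth and positive. By construction $\beta\ge0$. Lemma \ref{alg} then gives $Q_r+\frac r2Q=-r\beta<0$ for $r>0$. Now Proposition \ref{erdos} shows that for a.e.\ $w$
\begin{equation}\label{slice}
u(\cdot,w)=c(w)\,T_{a(w)}Q(\cdot,w),\qquad|c(w)|=1,\quad a(w)\in\C^n .
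\end{equation}

Suppose $k=1$. The slices of $u$ and $Q$ depend continuously on $w$ in $L^2(\C^n)$, and $T_a\to0$ weakly as $|a|\to\infty$. So \eqref{slice} holds for all $w$, with $a$ and $c$ continuous. In particular $u$ has no zeros and is smooth. The point $-a(w)$ is the unique maximum point of $|u(\cdot,w)|$, and it is nondegenerate because $Q_s\le-Q/2$. Hence $a$ and $c$ are smooth. Since $\partial_wQ$ is even in $z$ and $\nabla_zQ$ is odd,
$$\|\partial_wQ\|_2^2=\|\partial_wu\|_2^2\ge\big\|\partial_w|u|\big\|_2^2=\|\partial_wQ\|_2^2+\Big\|\frac{da}{dw}\cdot\nabla_zQ\Big\|_2^2 .$$
Thus $a$ is constant. Then $\|\partial_wu\|_2^2=\|\partial_wQ\|_2^2+\|c'Q\|_2^2$, so $c$ is constant too.

We next prove symmetry in $w$. The function $Q$ minimises $\langle(H+\omega)v,v\rangle/\|v\|_{p+1}^2$ over real $v\in\Sigma$. By duality, $Q^p$ maximises $\langle f,(H+\omega)^{-1}f\rangle/\|f\|_{(p+1)/p}^2$. The kernel of
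$$(H+\omega)^{-1}=\int_0^\infty e^{-t(H+\omega)}dt$$
is positive, and for $z\ne z'$ it is a strictly decreasing function of $|w-w'|$. We rearrange $Q^p$ in $w$ and use the strict Riesz inequality \cite[Theorem 3.9]{LL}. It shows that for a.e.\ $(z,z')$ the functions $Q(z,\cdot)$ and $Q(z',\cdot)$ are symmetric decreasing about a common point. So after a translation in $w$ we have $Q\in\K$.

Finally, for $k=0$ or $1$, the second variation of \eqref{sigma} gives $\langle\Lambda_+\xi,\xi\rangle\ge0$ for real $\xi\in\Sigma$ with $\int Q^p\xi=0$. Since $\langle\Lambda_+Q,Q\rangle<0$, it follows that $Q\in\B_\omega$.
\end{proof}

\section{Some auxiliary monotonicity estimates}\label{s5}

In this section we fix $Q\in\B_\omega$. Let $\lambda_0<0$ be the lowest eigenvalue of $\Lambda_+$, and $\phi_0>0$ the normalised eigenfunction. Differentiating \eqref{real}, we get
\begin{equation}\label{trans}
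\Lambda_+(-\partial_{x_1}Q)=\tfrac12x_1Q,\qquad\Lambda_+(-\partial_wQ)=0 .
\end{equation}
We have $-\partial_{x_1}Q>0$ for $x_1>0$. By the strong maximum principle, $-\partial_wQ>0$ for $w>0$.

We regard symmetric functions as functions on $[0,\infty)^{1+k}$, with the coordinatewise order and the lattice operations $\wedge$, $\vee$. \emph{Increasing} means nondecreasing for this order. For $f,h\ge0$ we write
$$f\preceq h\quad\text{if}\quad f(a)\,h(b)\le f(a\wedge b)\,h(a\vee b)\ \text{ for all }a,b .$$
Taking $b\le a$, we see that $f\preceq h$ implies that $h/f$ is increasing, when $f>0$. A function with $f\preceq f$ is called \emph{log-supermodular}. Products of such functions are again log-supermodular.

We use two classical inequalities, see \cite{AD}, \cite{FKG} and, for the continuous versions, \cite{KR}. The underlying measure is the product measure induced by Lebesgue measure on $\R^d$. The \emph{four functions theorem} states that if nonnegative functions satisfy $f_1(a)f_2(b)\le f_3(a\wedge b)f_4(a\vee b)$ for all $a,b$, then
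$$\int f_1\int f_2\le\int f_3\int f_4 .$$
The \emph{FKG inequality} states that if a probability measure $\mu$ has a positive log-supermodular density, and $f,h$ are increasing with $f,h,fh\in L^1(\mu)$, then
\begin{equation}\label{fkg}
\int fh\,d\mu\ge\int f\,d\mu\int h\,d\mu .
\end{equation}
The inequality is strict if $h$ is not constant and $f$ is $C^1$ with all partial derivatives positive in $(0,\infty)^{1+k}$. Indeed, $f\pm\epsilon\varphi$ is then increasing for any test function $\varphi$ on this open set and small $\epsilon$. So equality would make $h$ uncorrelated with every such $\varphi$.

The following lemma is the key step for $k=1$.

\begin{Lemma}\label{lsm}
The function $Q$ is log-supermodular, and for all $a,b$
\begin{equation}\label{sm}
P(a)+P(b)\le P(a\wedge b)+P(a\vee b).
\end{equation}
\end{Lemma}

\begin{proof}
For $k=0$ any two points are comparable and there is nothing to prove. Let $k=1$. On $\R^d\times\R^d$, with variables $X=(z,w)$ and $X'=(z',w')$, consider
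$$\Phi=Q(z',w)\,Q(z,w'),\qquad E=Q(z,w)\,Q(z',w')-\Phi .$$
We must show that $E\le0$ in $\Omega=\{|z|>|z'|,\ |w|<w'\}$. Note that $E=0$ on $\partial\Omega$.

In $\Omega$ let $a=(|z|,|w|)$ and $b=(|z'|,w')$, so that $\Phi=Q(a\wedge b)Q(a\vee b)$. Let a prime denote an operator acting in $X'$. Since $H+H'$ is invariant under the exchange of $z$ and $z'$, we have
$$(\Lambda_-+\Lambda_-')E=D\,\Phi,\qquad D=P(a)+P(b)-P(a\wedge b)-P(a\vee b).$$
Put $\lambda=\Phi/(Q(a)Q(b))$. Then $P(a\vee b)=\lambda^{p-1}P(a)P(b)/P(a\wedge b)$, and therefore
$$D=P(b)(1-\lambda^{p-1})-\big(P(a\wedge b)-P(a)\big)\Big(1-\frac{P(a\vee b)}{P(a)}\Big).$$
As $P$ is decreasing, this gives
\begin{equation}\label{Dineq}
D\le P(b)(1-\lambda^{p-1})\le(p-1)P(b)\log\frac1\lambda\le(p-1)P(b)\Big(\frac1\lambda-1\Big).
\end{equation}
Since $E=(1/\lambda-1)\Phi$, we obtain $(\Lambda_-+\Lambda_+')E\le0$ in $\Omega$.

Testing with $\varphi=E_+1_\Omega$ gives $\langle(\Lambda_-+\Lambda_+')\varphi,\varphi\rangle\le0$. The function $\varphi$ vanishes outside the half-space $\{w'>0\}$. On this half-space, $-Q(X)\,\partial_{w'}Q(X')$ is a positive solution for $\Lambda_-+\Lambda_+'$, by \eqref{trans}. By Lemma \ref{picone}, $\varphi$ is a multiple of this solution. As $\varphi$ vanishes for $|z|<|z'|$, it is zero.

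Thus $\lambda\ge1$, which is the first assertion. Then \eqref{Dineq} gives $D\le0$, which is \eqref{sm}.
\end{proof}

\begin{Lemma}\label{order}
Let $U_1,U_2$ be bounded continuous symmetric functions such that
$$U_1(a)+U_2(b)\le U_1(a\wedge b)+U_2(a\vee b)\quad\text{for all }a,b .$$
If $f,h\in L^2$ are continuous and $f\preceq h$, then $e^{-t(H-U_1)}f\preceq e^{-t(H-U_2)}h$ for $t>0$. Moreover, $(H+\omega)^{-1}$ maps $\K\cap L^{(p+1)/p}$ into $\K$.
\end{Lemma}

\begin{proof}
By Mehler's formula, the kernel of $e^{-tH}$ on symmetric functions is a product of kernels in $r$ and in $\eta$, each of the form $e(r)e(r')J(rr')$. Here $J(x)$ is the average of $e^{cx\theta_1}$ over $\theta$ in a unit sphere, for some $c>0$. This is a power series with nonnegative coefficients, so $\log J(e^x)$ is convex. Hence the kernel $K$ of $e^{-tH}$ satisfies
$$K(a,a')K(b,b')\le K(a\wedge b,a'\wedge b')\,K(a\vee b,a'\vee b').$$
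By the four functions theorem, $f\preceq h$ implies $e^{-tH}f\preceq e^{-tH}h$. By hypothesis it also implies $e^{tU_1}f\preceq e^{tU_2}h$.

The Trotter products converge in $L^2$, hence a.e.\ along a subsequence. So the required inequality holds for a.e.\ pair $(a,b)$. It then holds for all pairs, because the limits are continuous.

Finally, a symmetric function $u\geq0$ belongs to $\K$ if and only if $u\preceq e^{-r^2/4}$. Since $e^{-tH}e^{-r^2/4}=e^{-nt}e^{-r^2/4}$, the semigroup preserves $\K$. So does the resolvent.
\end{proof}

\begin{Proposition}\label{mono}
The function $\phi_0$ is log-supermodular and $Q/\phi_0$ is increasing. If $f$ is continuous, increasing and bounded below, then the functions
$$\phi_0^{-1}e^{-t\Lambda_+}(\phi_0f)\quad\text{and}\quad Q^{-1}e^{-t\Lambda_-}(Qf)$$
are increasing, provided that $\phi_0f\in L^2$, respectively $Qf\in L^2$.
\end{Proposition}

\begin{proof}
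By \eqref{sm} and the monotonicity of $P$, Lemma \ref{order} applies when $(U_1,U_2)$ is any of $(pP,pP)$, $(pP,P)$, $(P,P)$. Starting from $Q\preceq Q$, we obtain
$$e^{-t\Lambda_+}Q\preceq e^{-t\Lambda_+}Q,\qquad e^{-t\Lambda_+}Q\preceq e^{-t\Lambda_-}Q=Q .$$
Since $e^{\lambda_0t}e^{-t\Lambda_+}Q\to\langle Q,\phi_0\rangle\phi_0$ as $t\to\infty$, it follows that $\phi_0\preceq\phi_0$ and $\phi_0\preceq Q$.

For the last assertion we may add a constant to $f$ and assume $f\ge0$. Then $\phi_0\preceq\phi_0f$ and $Q\preceq Qf$. Lemma \ref{order} gives $\phi_0\preceq e^{-t\Lambda_+}(\phi_0f)$ and $Q\preceq e^{-t\Lambda_-}(Qf)$, as required.
\end{proof}

\section{Nondegeneracy and uniqueness}\label{s6}

Let $Q\in\B_\omega$ and put $\xi_0=\frac2{p-1}Q+X\cdot\nabla Q$. From \eqref{real} we compute
\begin{equation}\label{scal}
\Lambda_+Q=-(p-1)Q^p,\qquad\Lambda_+\xi_0=-2(\omega+s)Q .
\end{equation}
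The relation $\langle\Lambda_+\xi_0,Q\rangle=\langle\xi_0,\Lambda_+Q\rangle$ is the Pohozaev identity
\begin{equation}\label{poh}
\int(\omega+s)Q^2=\kappa\int Q^{p+1},\qquad\kappa=1-\frac{d(p-1)}{2(p+1)} .
\end{equation}
Note that $\kappa>0$, because $p$ is subcritical.

\begin{Proposition}\label{nd1}
For $Q\in\B_\omega$, the operator $\Lambda_+$ has trivial kernel on symmetric functions.
\end{Proposition}

\begin{proof}
Suppose that the kernel is not trivial, and let $\Pi$ be the orthogonal projection onto it. Bounded continuous increasing functions span a dense subspace of the symmetric functions in $L^2(\phi_0^2\,dX)$. So there is such a function $f$ with $\phi=\Pi(\phi_0f)\ne0$. Since $\lambda_0$ is the only negative eigenvalue,
$$e^{-t\Lambda_+}(\phi_0f)-e^{-\lambda_0t}\langle\phi_0f,\phi_0\rangle\phi_0\longrightarrow\phi\quad\text{in }L^2\text{ as }t\to\infty .$$
By Proposition \ref{mono}, $\phi/\phi_0$ is increasing. It is not constant, since $\phi\perp\phi_0$. By \eqref{scal},
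\begin{equation}\label{orth}
\int Q^p\phi=0,\qquad\int(\omega+s)Q\phi=0 .
\end{equation}

Consider the function $h=\omega+s-\kappa P$. Its partial derivatives in $r$ and $\eta$ are positive in $(0,\infty)^{1+k}$. By Proposition \ref{mono}, $h_t=Q^{-1}e^{-t\Lambda_-}(Qh)$ is increasing for all $t\geq0$. Put
$$J(t)=\big\langle e^{-t\Lambda_-}(Qh),\phi\big\rangle .$$
By \eqref{orth}, $J(0)=0$. By \eqref{poh}, $Qh$ is orthogonal to the kernel of $\Lambda_-$, so $J(t)\to0$ as $t\to\infty$.

On the other hand $\Lambda_-\phi=(p-1)P\phi$, and hence
$$J'(t)=-(p-1)\int h_t\,\frac\phi{\phi_0}\;Q^p\phi_0\,dX .$$
The density $Q^p\phi_0$ is log-supermodular, and $\phi/\phi_0$ has mean zero with respect to it, by \eqref{orth}. So \eqref{fkg} gives $J'(t)\le0$ for all $t\ge0$, and its strict form gives $J'(0)<0$. This contradicts $J(0)=J(\infty)=0$.
\end{proof}

\begin{Proposition}\label{nd2}
For $Q\in\B_\omega$, every solution $\xi\in H^1_A$ of \eqref{lin}, with $Q$ in place of $Q_\omega$, is a real linear combination of $iQ$, $L_jQ$, $M_jQ$ and $\partial_wQ$.
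\end{Proposition}

\begin{proof}
We use the notation of Lemma \ref{alg}. As $Q\in\K$, we have $\alpha>\beta>0$ for $s>0$. We claim that also $\chi>0$ there. The function
$$v=x_1y_1\chi=\partial_{x_1}\partial_{y_1}Q-\tfrac14x_1y_1Q$$
belongs to $\Sigma$. By \eqref{ec} it satisfies $\Lambda_+v>0$ in $\Omega=\{x_1>0,\ y_1>0\}$, and it vanishes on $\partial\Omega$. So $\varphi=v_-1_\Omega$ satisfies $\langle\Lambda_+\varphi,\varphi\rangle\le0$. By \eqref{trans} and Lemma \ref{picone}, $\varphi$ is a multiple of $\partial_{x_1}Q$ on $\{x_1>0\}$. As it vanishes for $y_1<0$, it is zero. Thus $\chi\ge0$, and the claim follows from Lemma \ref{alg}.

Let $Y$ be a spherical harmonic on $S^{2n-1}$ of bidegree $(j,l)$. Put $\ell=j+l$ and $m=j-l$. Let $f_1(r,w)$ and $f_2(r,w)$ be the coefficients of $\xi$ and $\bar\xi$ along $Y$. Then $f_1Y,f_2Y\in\Sigma$, and \eqref{lin} gives
\begin{align*}
\big(H_\ell+\omega+m-\tfrac{p+1}2P\big)f_1-\tfrac{p-1}2Pf_2&=0,\\
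\big(H_\ell+\omega-m-\tfrac{p+1}2P\big)f_2-\tfrac{p-1}2Pf_1&=0,
\end{align*}
where $H_\ell$ is the operator induced by $H$ in degree $\ell$. Let $q_{\ell,m}$ be the quadratic form of this system, so that $q_{\ell,m}(f_1,f_2)=0$.

Let $\ell\ge1$ and write $f_1=r^\ell\alpha\,e_1$, $f_2=r^\ell\beta\,e_2$. Using \eqref{ea}, \eqref{eb} and integration by parts, we find
\begin{multline*}
q_{\ell,-\ell}(f_1,f_2)\ge\int r^{2\ell}\Big[\alpha^2|\nabla e_1|^2+\beta^2|\nabla e_2|^2+\tfrac{p-1}2P\alpha\beta\,|e_1-e_2|^2\\
+2(\ell-1)\chi\big(\alpha|e_1|^2+\beta|e_2|^2\big)\Big]\,r^{2n-1}dr\,dw .
\end{multline*}
Indeed, this is an identity for smooth functions with compact support in $\{r>0\}$. These are dense in the form domain, so the inequality follows from Fatou's lemma.

For $\ell\ge2$ the form $q_{\ell,-\ell}$ is therefore positive on nonzero pairs. So is $q_{\ell,\ell}$, which is obtained by exchanging $f_1$ and $f_2$. So is $q_{\ell,m}$ for $|m|\le\ell$, being a convex combination of the two. Hence $\xi$ has no component of degree $\ell\ge2$.

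For $\ell=1$ and $m=-1$ we get that $e_1=e_2$ is constant. The components with $m=1$ are determined from these by conjugation. So the part of $\xi$ of degree one is $\sum_j(c_j\bar z_j\alpha+\bar c_jz_j\beta)$ with $c_j\in\C$. These functions form the real span of
$$L_jQ=-\tfrac12(\bar z_j\alpha+z_j\beta),\qquad M_jQ=-\tfrac i2(\bar z_j\alpha-z_j\beta).$$

The part of degree zero satisfies $\Lambda_-\im\xi=0$ and $\Lambda_+\re\xi=0$. The first equation makes $\im\xi$ a multiple of $Q$. The part of $\re\xi$ which is odd in $w$ is a multiple of $\partial_wQ$, by \eqref{trans} and Lemma \ref{picone}. The even part vanishes by Proposition \ref{nd1}.
\end{proof}

\begin{Proposition}\label{branch}
Let $Q_0\in\B_{\omega_0}$. There is a $C^1$ curve $\omega\mapsto Q(\omega)\in\B_\omega\subset\Sigma$, defined on a neighbourhood of $[\omega_0,\infty)$, with $Q(\omega_0)=Q_0$. Curves through distinct elements of $\B_{\omega_0}$ do not meet. Along the curve, $I=\int Q^{p+1}$ and $N=\int Q^2$ satisfy
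\begin{equation}\label{Iprime}
I'(\omega)=\frac{p+1}{p-1}\,N(\omega).
\end{equation}
\end{Proposition}

\begin{proof}
We work with real symmetric functions in $\Sigma$, with the inner product $\langle(H+\omega_0)\,\cdot,\cdot\rangle$. We use the normalised iteration of Petviashvili, see \cite{PS},
$$\Psi_\omega(u)=\|u\|_{p+1}^{-p}\,(H+\omega)^{-1}\big(|u|^{p-1}u\big).$$
This map is $C^1$ in $(\omega,u)$ for $u\ne0$. It preserves $\K$, by Lemma \ref{order}. Its fixed points in $\K$ are the functions $\|Q\|_{p+1}^{-p}Q$, where $Q\in\K$ is a nonzero solution of \eqref{real}.

Let $u_0$ be the fixed point corresponding to $Q_0$. By homogeneity, $\Psi_{\omega_0}'(u_0)$ annihilates $Q_0$. On the orthogonal complement of $Q_0$ it equals $K=(H+\omega_0)^{-1}pQ_0^{p-1}$. The operator $K$ is compact, self adjoint and nonnegative, and $KQ_0=pQ_0$. By the definition of $\B_{\omega_0}$, it has only one eigenvalue greater than $1$. By Proposition \ref{nd1}, $1$ is not an eigenvalue. Hence $\|\Psi_{\omega_0}'(u_0)\|<1$.

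For $\omega$ near $\omega_0$, the map $\Psi_\omega$ is therefore a contraction of a small ball about $u_0$. Its unique fixed point there is $C^1$ in $\omega$. It lies in $\K$, since it is the limit of the iterates of $u_0$. The condition on the eigenvalues of $K$ is open, so the corresponding solution is in $\B_\omega$. This gives local existence and local uniqueness of the curve.

The derivative $\psi=\partial_\omega Q$ satisfies $\Lambda_+\psi=-Q$. With \eqref{scal} this gives $(p-1)\int Q^p\psi=N$, which is \eqref{Iprime}. Since
$$I=\langle(H+\omega)Q,Q\rangle\ge(n+\omega)N,$$
equation \eqref{Iprime} bounds $I$, and hence $\|Q\|_\Sigma$, on bounded subintervals of $[\omega_0,\infty)$.

Suppose the curve is defined up to a finite value $\omega_1$. By Lemma \ref{compact}, $Q(\omega)$ converges in $L^{p+1}$ along some sequence $\omega\to\omega_1$, and then in $\Sigma$ by the equation. The limit is a solution in $\K$, and it is nonzero by the Sobolev inequality. Its operator $\Lambda_+$ has at least one negative eigenvalue by \eqref{scal}, and at most one by continuity. So the limit belongs to $\B_{\omega_1}$, and the local result extends the curve beyond $\omega_1$.
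\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm2})]
By Propositions \ref{sym}, \ref{nd2} and \ref{branch}, it remains only to show that $\B_{\omega_0}$ has at most one element. Suppose that it has two. Let $Q(\omega)\ne\tilde Q(\omega)$ be the corresponding curves. For $\omega>0$ put
$$R_\omega(X)=\omega^{-\frac1{p-1}}\,Q(\omega)(X/\sqrt\omega),$$
and define $\tilde R_\omega$ in the same way. Both functions solve
$$-\Delta R+R+\frac{|z|^2}{4\omega^2}R=R^p .$$
By \eqref{poh} we have $\omega N\le\kappa I$, so \eqref{Iprime} gives $\omega I'\le\big(\frac{p+1}{p-1}-\frac d2\big)I$. This says that
$$\int R_\omega^{p+1}=\omega^{\frac d2-\frac{p+1}{p-1}}I(\omega)$$
is nonincreasing. Hence $R_\omega$ is bounded in $H^1$ as $\omega\to\infty$. It is bounded away from zero in $L^{p+1}$, by the Sobolev inequality.

By Lemma \ref{compact}, every sequence $\omega\to\infty$ has a subsequence along which $R_\omega$ converges in $L^{p+1}$ to a positive symmetric $H^1$ solution of $-\Delta R+R=R^p$. By \cite{GNN} and \cite{Kw} there is only one such solution $R$. Moreover, the kernel of $-\Delta+1-pR^{p-1}$ is spanned by the first derivatives of $R$, see \cite{W}, \cite{Kw}, \cite{CGNT}. So $R_\omega$ and $\tilde R_\omega$ both converge to $R$ in $L^{p+1}$.

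The function $D_\omega=(R_\omega-\tilde R_\omega)/\|R_\omega-\tilde R_\omega\|_{H^1}$ satisfies
$$\Big(-\Delta+1+\frac{|z|^2}{4\omega^2}\Big)D_\omega=W_\omega D_\omega,\qquad W_\omega\to pR^{p-1}\ \text{ in }L^{\frac{p+1}{p-1}} .$$
Let $D$ be a weak $H^1$ limit of $D_\omega$ along a subsequence. Then
$$1\le\int W_\omega D_\omega^2\longrightarrow p\int R^{p-1}D^2,$$
so $D\ne0$. Thus $D$ is a nonzero even element of the kernel of $-\Delta+1-pR^{p-1}$. This is impossible, since the derivatives of $R$ are odd.
\end{proof}

\section{Stability}\label{s7}

From now on $I(\omega)=\int Q_\omega^{p+1}$ and $N(\omega)=\int Q_\omega^2$.

\begin{Proposition}\label{slope}
If $p<1+4/d$, or if $k=0$ and $p=1+4/d$, then $N'(\omega)>0$ for all $\omega>-n$.
\end{Proposition}

\begin{proof}
Write $Q=Q_\omega$ and $\psi=\partial_\omega Q$, so that $\Lambda_+\psi=-Q$ and $N'=2\int Q\psi$. On symmetric functions orthogonal to $\phi_0$, the operator $\Lambda_+$ has a positive lower bound, by Proposition \ref{nd1}. Hence
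$$-\psi=\frac{\langle Q,\phi_0\rangle}{\lambda_0}\,\phi_0+\int_0^\infty\Big(e^{-t\Lambda_+}Q-e^{-\lambda_0t}\langle Q,\phi_0\rangle\phi_0\Big)dt .$$
Since $Q/\phi_0$ is increasing, Proposition \ref{mono} shows that $-\psi/\phi_0$ is increasing. It is not constant, for otherwise $Q$ would be a multiple of $\phi_0$ and $P$ would be constant.

Let $\bar s>0$ be the mean of $s$ for the log-supermodular density $Q\phi_0$. By \eqref{fkg} we have $\int sQ\psi\le\bar s\int Q\psi$, with strict inequality if $k=0$. Together with \eqref{scal} this gives
$$(\omega+\bar s)N'\ge2\int(\omega+s)Q\psi=\int\xi_0Q=\Big(\frac2{p-1}-\frac d2\Big)N\ge0 .$$
Under our hypotheses at least one of the two inequalities is strict. So the continuous function $N'$ never vanishes, and it is positive for $\omega\ge0$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm3})]
The second assertion is Proposition \ref{slope}. For the first we follow the argument of Shatah \cite{Sh}. For each $\nu>-n$, the action
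$$S_\nu(u)=\tfrac12\|\nabla_Au\|_2^2+\tfrac\nu2\|u\|_2^2-\tfrac1{p+1}\|u\|_{p+1}^{p+1}$$
is conserved by \eqref{nls}. Let $b(\nu)=S_\nu(Q_\nu)=\frac{p-1}{2(p+1)}I(\nu)$. By \eqref{Iprime}, $b'=N/2$ and $I$ is strictly increasing. Since $Q_\nu$ attains \eqref{sigma},
\begin{equation}\label{barrier}
\|u\|_{p+1}^{p+1}=I(\nu)\quad\Longrightarrow\quad S_\nu(u)\ge b(\nu).
\end{equation}

Suppose $N'(\omega)>0$. For small $\epsilon>0$ and $\nu=\omega\pm\epsilon$ we have
$$S_\nu(Q_\omega)=b(\omega)+(\nu-\omega)b'(\omega)<b(\nu).$$
If $f$ is close enough to $Q_\omega$, then $S_\nu(u(t))=S_\nu(f)<b(\nu)$ for both values of $\nu$. By \eqref{barrier} and continuity in time,
$$I(\omega-\epsilon)<\|u(t)\|_{p+1}^{p+1}<I(\omega+\epsilon)$$
as long as the solution exists. By conservation of $S_\omega$, the solution is bounded in $H^1_A$, and so it is global.

Now let $f_m\to Q_\omega$ in $H^1_A$, let $u_m$ be the corresponding solutions, and let $t_m\in\R$ be arbitrary. By what we have shown, $\|u_m(t_m)\|_{p+1}^{p+1}\to I(\omega)$ and $S_\omega(u_m(t_m))\to b(\omega)$. So $u_m(t_m)$ is a minimising sequence for \eqref{sigma}, with the normalisation of a ground state in the limit. By Lemma \ref{compact} and Theorem \ref{thm2}, its distance from the set $\{e^{i\theta}T_aQ_\omega\}$ tends to zero.
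\end{proof}

\section{Appendix}

We recall here the standard facts used above.

\begin{Lemma}\label{compact}
A bounded sequence in $H^1(\R^d)$ of nonnegative symmetric functions, nonincreasing in $r$ and $\eta$, is precompact in $L^{p+1}$. A minimising sequence for \eqref{sigma}, normalised in $L^{p+1}$, is precompact in $H^1_A$ after suitable magnetic translations.
\end{Lemma}

\begin{proof}
Summing the Sobolev inequality over the unit cubes $C$ of a lattice, we have for any union $\Omega$ of such cubes
\begin{equation}\label{cubes}
\int_\Omega|v|^{p+1}\le c\,\sup_{C\subset\Omega}\|v\|_{L^{p+1}(C)}^{p-1}\,\|v\|_{H^1}^2 .
\end{equation}
In the first case, monotonicity gives $\int_Cv^{p+1}\le c/R$ for cubes at a large distance $R$ from the origin. So \eqref{cubes} and Rellich's theorem give the assertion.

In the second case, apply \eqref{cubes} to the moduli. After magnetic translations, a subsequence has a weak limit $u\ne0$. Let $t=\|u\|_{p+1}^{p+1}\in(0,1]$. The Brezis--Lieb lemma gives
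$$\sigma(\omega)\ge\sigma(\omega)\big(t^{\frac2{p+1}}+(1-t)^{\frac2{p+1}}\big).$$
Hence $t=1$, and the convergence is strong.
\end{proof}

\begin{Lemma}\label{decay}
A nonzero solution $Q\ge0$ of \eqref{real} in $\Sigma$ is positive, smooth and bounded, and tends to zero at infinity. Its derivatives up to order three, multiplied by any polynomial, belong to $L^2$.
\end{Lemma}

\begin{proof}
Since $p$ is subcritical and $-\Delta Q\le|\omega|Q+Q^p$, Moser iteration shows that $Q$ is bounded and tends to zero. It is positive by the strong maximum principle, and then smooth. As $H+\omega\ge n+\omega>0$ and $Q^{p-1}\to0$, Agmon's argument gives $e^{\epsilon|X|}Q\in L^2$ for some $\epsilon>0$. Interior elliptic estimates on unit balls, together with $|\nabla(Q^p)|\le C|\nabla Q|$, give the bounds for the derivatives.
\end{proof}

\begin{Lemma}\label{picone}
Let $\Lambda=-\Delta+W$, where $W$ is smooth and bounded below. Let $\Omega$ be an open half-space, and let $h$ be smooth and positive in $\Omega$ with $\Lambda h\ge0$. Suppose that a real function $\varphi$ in the form domain of $\Lambda$ vanishes outside $\Omega$, and that $\langle\Lambda\varphi,\varphi\rangle\le0$. Then $\varphi$ is a constant multiple of $h$ in $\Omega$.
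\end{Lemma}

\begin{proof}
For $\varphi\in C_c^\infty(\Omega)$, integration by parts gives
$$\langle\Lambda\varphi,\varphi\rangle=\int h^2|\nabla(\varphi/h)|^2+\int\frac{\Lambda h}h\,\varphi^2\ge\int h^2|\nabla(\varphi/h)|^2 .$$
The inequality extends to the given $\varphi$ by density and Fatou's lemma.
\end{proof}

\end{document}
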